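# Deterministic Fully Dynamic Connectivity in $O(\log^{3/2} n\,(\log\log n)^2)$ Amortized Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic data structure for fully dynamic graph connectivity with $O(\log^{3/2}n\,(\log\log n)^2)$ amortized update time and $O(\log n/\log\log n)$ worst-case query time. The best previous deterministic update time was $O(\log^2 n/\log\log n)$, due to Wulff-Nilsen, with the same query time.

## 1. Introduction

We maintain a simple undirected graph on $n$ vertices, initially empty, under edge insertions and deletions. A query asks whether two vertices are connected.

**Previous results.** Holm, de Lichtenberg and Thorup [7] gave a deterministic structure with $O(\log^2 n)$ amortized update time. Wulff-Nilsen [14] improved this to $O(\log^2 n/\log\log n)$. To our knowledge this is still the best deterministic amortized bound; see the recent account in [1]. Both structures answer queries in $O(\log n/\log\log n)$ time, which is optimal for polylogarithmic update time [11].

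With randomization, Huang, Huang, Kopelowitz, Pettie and Thorup [8], building on Thorup [13], achieve $O(\log n(\log\log n)^2)$ expected amortized update time. Polylogarithmic worst-case update time is known only with randomization [9, 10]. The deterministic worst-case bound is $n^{o(1)}$ [3].

We lower the exponent of $\log n$ in the deterministic amortized bound from $2$ to $3/2$.

**Theorem 1.** *There is a deterministic data structure for fully dynamic connectivity that, after $O(n)$ initialization, supports updates in $O(\log^{3/2}n\,(\log\log n)^2)$ amortized time and queries in $O(\log n/\log\log n)$ worst-case time.*

The model is that of [14]: a pointer machine with $\Theta(\log n)$-bit words and standard $AC^0$ instructions. Our structure does not maintain an explicit spanning forest. With $m$ edges it uses $O((n+m)\log^2 n)$ space, whereas [14] uses linear space.

**The idea.** In [14], an edge is promoted through $O(\log n)$ levels. At each level, the search for a replacement path spends $O(\log n/\log\log n)$ time finding the cluster that contains the edge's far endpoint.

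We perform no such search. Each cluster has a large subcluster, its *core*, and labels on the other subclusters certify that they are connected to the core. Repairing a label requires only listing incident edges, which is cheap.

The number of edge endpoints allowed to carry label $c$ decreases by a factor $2^{\Theta(\sqrt{\log n})}$ with each increment of $c$. Hence there are only $O(\sqrt{\log n})$ labels. When a label is overfull, we promote a batch of edges. Their far endpoints must then be located, but they were seen recently relative to the work available for the batch. We show that this reduces the cost to about $\sqrt{\log n}$ per endpoint.

**Borrowed ideas.**

- Edge levels come from [7], and the cluster forest from [13, 14].
- The labels are in the style of Even and Shiloach [6].
- De Man et al. [4] observed that promoting edges until the size limit blocks them makes clusters star-shaped.
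- Section 6 adapts the shared shortcuts and lazy local trees of [8, 13], with a different potential function and a search in the style of van Emde Boas [5].
- The schedule in Section 5 resembles the logarithmic method [2].

The proofs assume only balanced trees and union–find with inverse-Ackermann amortized time [12].

## 2. The cluster forest and three tools

### 2.1 Parameters

Logarithms are to base 2, and $n$ exceeds a suitable constant. Put $\kappa_j=(7/8)^j n$. Let $H=\Theta(\log n)$ be the least power of two with $\kappa_{H-1}<2$, and put
$$g=\log H,\qquad t=\lceil\sqrt H\rceil .$$
A *step* is $O(g)$ time, and a *unit* is $g$ steps. Our goal is $O(Ht)$ units per update.

A mask of $O(H)$ bits occupies $O(1)$ words. Every table has polylogarithmic size and is stored as a binary tree. A table lookup, or finding a set bit of a mask, therefore takes one step. Real thresholds are rounded in advance.

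We restart the structure after $\lceil (n+m_0)/2\rceil$ updates, where $m_0$ is the number of edges at the previous restart, and reinsert the current edges. This changes the amortized time by a constant factor, and it makes the space bound follow from the time bound. We may thus number the updates $T=1,\dots,U$, with $U=O(n^2)$.

### 2.2 The forest

Each edge has a *level*, which starts at 0 and never decreases. Let $G_j$ consist of all vertices and the edges of level at least $j$.

For $0\le j\le H$, the *nodes* at depth $j$ of the cluster forest are the components of $G_j$, regarded as vertex sets. Parents are given by inclusion. Each node stores its size, parent and children. We maintain:

$$\text{a node at depth } j \text{ with at least two vertices has at most }\kappa_j\text{ vertices.}\tag{1}$$

Thus levels are at most $H-2$, and the leaves are the vertices. The path above a vertex is created when the vertex is first used.

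The forest changes by two operations.

- A *merge* takes two siblings or two roots $X,X'$, where $X'$ has one child. It moves that child to $X$ and removes $X'$.
- A *split* moves one child of a node $K$ to a new sibling or root $K'$.

Splits occur only in deletions, under the following discipline. After removing an edge $uv$ of level $\ell$, the deletion runs through *stages* $\ell,\ell-1,\dots$. Stage $i$ performs at most one split, which is at depth $i$ and separates $u$ from $v$. If it performs none, the deletion ends. Stage $i$ merges only at depths greater than $i$, and it accesses only colors (defined below) of level at least $i$.

Until it is split or the deletion ends, a depth-$j$ node containing $u$ and $v$, for $j\le\ell$, is a component of $G_j+uv$. It may be disconnected in $G_j$.

### 2.3 The tools

Every node receives a *name* when it is created. A merge unites the names of its two nodes in a union–find structure. In a split, $K$ keeps its names. Resolving a name takes one amortized step.

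A *trail of a vertex $x$ from depth $d$* is a persistent complete binary tree with leaves $0,\dots,H-1$. For $j\ge d$, leaf $j$ holds the name of a depth-$j$ node. The trail is *exact* if these nodes are the current ancestors of $x$. Merges preserve exactness, but splits need not.

A trail has *date* $D$ if it was exact at some moment of update $D$. We store a date with each trail. Reading an entry takes one step. By path copying, so does replacing a prefix or a subtree.

**Lemma 2 (locating).** *With an amortized overhead of $O(H)$ units per update and $O(1)$ units per merge or split, the following hold.*

1. *Exact trails of the endpoints of the current update are always available.*
2. *During update $T$, for any $0<r\le\Delta$, any $k$ trails with dates greater than $T-\Delta$ can be made exact in $O(1+r+k(1+\log(\Delta/r)))$ units.*

For each level $i$ we keep two vertex sets $\mathrm{out}_i\subseteq\mathrm{all}_i$, called the *colors of level $i$*.

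**Lemma 3 (colors).** *The following operations have the stated amortized costs. Here $\lambda$ is a color of level $i$, the node $X$ has depth $i+1$, and trails are from depth $i+1$.*

- *(a) Test whether $X$ meets $\lambda$, in $O(1)$ units. List the $k$ vertices of $X\cap\lambda$ with exact trails, in $O(1+k)$ units.*
- *(b) Remove a vertex from $\lambda$, without being given a trail, in $O(1)$ units. If its depth-$(i+1)$ ancestor no longer meets $\lambda$, that ancestor is reported.*
- *(c) Add a vertex to $\lambda$, given an exact trail, in $O(t)$ units.*
- *(d) If $X\cap\mathrm{out}_i=\emptyset$, add any subset of $X\cap\mathrm{all}_i$ to $\mathrm{out}_i$, given exact trails, in $O(1+|X\cap\mathrm{all}_i|)$ units in total.*
- *(e) Process a merge in $O(t)$ units, and all splits of one deletion in $O(Ht)$ units.*

**Lemma 4 (queries).** *Suppose that whenever a merge or split occurs at depth $j$, every node at a depth $j'>j$ with at least two children has more than $\kappa_{j'+1}$ vertices. Then, with $O(t)$ units per merge or split, the root above any vertex can be found in $O(H/g)$ worst-case time.*

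Sections 5–7 prove these lemmas.

## 3. The algorithm

### 3.1 Labels

Put
$$C=2+\lceil 2\log n/t\rceil=O(t),\qquad N_c=2^{t(C-c)}.$$
Then $N_2\ge n^2$, $N_C=1$ and $N_c/N_{c+1}=2^t$.

A depth-$i$ node is *active* if it contains a level-$i$ edge. Every child of an active node has a nonnegative integer *label*. One child may be designated the *core*; it has label 0. A node that becomes inactive forgets its core.

An edge consists of two *half-edges*, one at each endpoint, which are each other's *mates*. A level-$i$ half-edge stores the label of the depth-$(i+1)$ node containing it. It also stores a trail from depth $i+1$, which may be inexact. It is *outgoing* if its label exceeds its mate's label.

Each vertex lists its half-edges by level and counts the outgoing ones. It belongs to $\mathrm{all}_i$ if it has a level-$i$ half-edge, and to $\mathrm{out}_i$ if it has an outgoing one.

To *scan* a depth-$(i+1)$ node is to list its level-$i$ half-edges by Lemma 3(a) and give them exact trails. Such a node is *stuck* if it is not a core and has level-$i$ half-edges, none of them outgoing.

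Level $i$ is *settled* if the following hold.

- **(S1)** Every active depth-$i$ node $K$ has $|K|>\kappa_{i+1}$.
- **(S2)** Every such $K$ has a core with more than $\sigma(K)-\kappa_i/8$ vertices. Here $\sigma(K)$ is the size of the core at the end of the last rebuild of $K$.
- **(S3)** No node at depth $i+1$ is stuck.
- **(S4)** For each $c\ge3$, at most $N_c$ level-$i$ half-edges have label $c$.

Condition (S4) counts half-edges in the whole graph. It implies that their labels are at most $C$. Between updates, all levels are settled.

### 3.2 Procedures

Whenever a procedure is called at level $i$, all greater levels are settled and all nodes deeper than $i$ are connected.

A set $F$ of level-$i$ edges is *admissible* if every component of $G_{i+1}\cup F$ containing an edge of $F$ has at most $\kappa_{i+1}$ vertices.

**Promote$(i,F)$.** The set $F$ is admissible, and its half-edges have exact trails.

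1. Remove $F$ from level $i$. Use the trails to find the groups of depth-$(i+1)$ nodes connected by $F$.
2. Merge each group into its active member, or into an arbitrary member if none is active. An active member keeps its core and the labels of its children. All other children of the merged node get label 1.
3. Add $F$ to level $i+1$ and call Settle$(i+1)$.

By (S1), two active members would together have more than $2\kappa_{i+2}>\kappa_{i+1}$ vertices. So a group has at most one active member. Every inactive member has one child, so the merges are legal. Admissibility preserves (1).

**Rebuild$(K)$.** The node $K$ is active and has depth $i$. Call a level-$i$ edge *old* if it has survived an earlier rebuild at level $i$, and *new* otherwise.

1. Scan all children of $K$.
2. If $|K|\le\kappa_{i+1}$ or $K$ has no core, let $F=\emptyset$. Otherwise divide the old edges of $K$ into those with an endpoint in the core and those without, and let $F$ be the larger class.
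3. Extend $F$ greedily to a maximal admissible set of level-$i$ edges of $K$. Call Promote$(i,F)$.
4. If $K$ is still active, make a largest child the core and record its size as $\sigma(K)$. Give it label 0 and give all other children label 1. Update the half-edges and colors.

**Raise$(X)$.** The node $X$ is stuck. Scan it and add 1 to its label and to the labels of its half-edges. Some of these half-edges become outgoing; use Lemma 3(d). Some mates cease to be outgoing; use Lemma 3(b).

**Collapse$(i,c)$.** Here $c\ge2$, and more than $N_{c+1}$ level-$i$ half-edges have label $c+1$.

1. Scan every depth-$(i+1)$ node that has level-$i$ half-edges and label greater than $c$. Let $F$ be the set of scanned edges whose two labels are both at least $c$.
2. The unscanned half-edges of $F$ have label $c$. Make their trails exact by Lemma 2, with $\Delta=N_c$ and $r=N_{c+1}$.
3. Give label $c$ to all scanned nodes and half-edges. Call Promote$(i,F)$. The merged nodes keep label $c$.

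A scanned half-edge outside $F$ has a mate with label less than $c$, so it remains outgoing.

**Settle$(i)$.** First rebuild every active depth-$i$ node that violates (S1) or (S2). Then, while (S3) or (S4) fails, perform a collapse if (S4) fails, and otherwise raise a stuck node.

Collapses have priority, so labels never exceed $C+1$.

### 3.3 Updates

Update $T$ begins with a *periodic scan*. For each $c\in\{2,\dots,C\}$ such that $N_c$ divides $T$, and for each level $i$, scan all nodes having level-$i$ half-edges of label $c$.

**Insert$(u,v)$.** Regard the new edge as having level $-1$, and call Promote$(-1,\{uv\})$. This set is admissible because $\kappa_0=n$.

**Delete$(u,v)$.** Remove the edge, and let $\ell$ be its level. For $i=\ell,\ell-1,\dots,0$, perform the following stage, where $K$ is the depth-$i$ node containing $u$ and $v$.

1. Call Settle$(i)$. Let $X_u$ and $X_v$ be the children of $K$ containing $u$ and $v$.
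2. If $X_u=X_v$, or both have level-$i$ half-edges, stop.
3. Split off one of $X_u,X_v$ that has no level-$i$ half-edge, creating $K'$. If the parent of $K$ is active, $K'$ inherits the label of $K$. If $K$ was a core, the larger of $K,K'$ is now that core.
4. Call Settle$(i)$ again, since $K$ has shrunk.

**Connected$(u,v)$.** Compare the roots above $u$ and $v$, using Lemma 4.

**Bookkeeping.** For each level and label we keep the number of half-edges and a list of the nodes containing them. Masks record which labels are nonempty and which are overfull.

A node is queued for a stuckness test when it is relabelled, merged or split, gains a half-edge, or loses its last outgoing half-edge. The last event is reported by Lemma 3(b). A node is queued for a test of (S1) and (S2) when it becomes active or when it or its core is split. All this costs $O(1)$ units per change.

## 4. Analysis

### 4.1 Correctness

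**Lemma 5.** *After a rebuild of a depth-$i$ node, all its remaining level-$i$ edges join the core to another child. Between rebuilds the core only shrinks, and it always has more than $\kappa_i/8$ vertices.*

*Proof.* By maximality of $F$, a remaining edge joins distinct children of total size greater than $7\kappa_i/8$. Hence $\sigma(K)>7\kappa_i/16$. Any two children other than the core have total size less than $9\kappa_i/16$, so the edge meets the core.

A core is never raised, and collapses merge only nodes of label at least 2. Between rebuilds, the core therefore changes only by splits. Such a split happens in stage $i+1$, when level $i$ is still settled. By (S2), the core then has more than $5\kappa_i/16$ vertices. It retains at least half of them, which is more than $\kappa_i/8$. ∎

**Lemma 6.** *Every set passed to Promote is admissible.*

*Proof.* A set of level-$i$ edges avoiding the cores is admissible, because each group it connects has at most $\kappa_i-\kappa_i/8=\kappa_{i+1}$ vertices. This covers collapses, and also the class of old edges without an endpoint in the core.

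It remains to consider the old edges meeting the core in step 2 of a rebuild. Let $K_0$ and $R_0$ be the node and its core at the end of its previous rebuild. Let $R\subseteq R_0$ be the current core. In this case (S2) has failed, so $|R|\le|R_0|-\kappa_i/8$.

Consider an old edge $xy$ with $x\in R$. By Lemma 5, the previous rebuild left $y$ in a child of label 1 contained in $K_0\setminus R_0$. Since then, $x$ has always been in the core. The child containing $y$ has therefore always had an outgoing half-edge, so it was never raised. Its label stayed 1, so it took part in no collapse. Hence it is still contained in $K_0\setminus R_0$.

The group connected by these edges thus lies in $R\cup(K_0\setminus R_0)$. This set has at most $\kappa_i-\kappa_i/8$ vertices. ∎

A rebuild establishes (S1) and (S2) for its node, and raises and collapses preserve them. By downward induction on $i$, all levels from $i$ onward are settled when Settle$(i)$ returns. Termination follows from the counts in Section 4.2, which hold for every finite prefix of the execution.

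Now consider step 2 of stage $i$ of a deletion. The node $K$ is either connected in $G_i$ or has two components, one containing $u$ and the other $v$.

Labels decrease along outgoing half-edges. By (S3), every child with a level-$i$ half-edge is therefore connected to the core. So if the deletion stops, $u$ and $v$ are connected in $G_i$, and no shallower component has changed.

Otherwise the child that is split off is one of the two components, and the split is correct. If $K$ is active, its core has a level-$i$ half-edge and so stays in $K$.

Thus the forest is correct after every update. The hypothesis of Lemma 4 follows from (S1), since a connected node with two or more children is active.

Finally, we justify step 2 of Collapse. A half-edge has an exact trail whenever it receives a label, and we then set its date to the current update. Label $c$ is also scanned every $N_c$ updates. So during update $T$, every half-edge of label $c\in\{2,\dots,C\}$ has date greater than $T-N_c$.

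### 4.2 Running time

An *arrival* is the event that an edge enters a level. There are $A\le HU$ arrivals.

**Lemma 7.** *Summed over all rebuilds, the number of edges scanned is at most $3A$.*

*Proof.* If $|K|\le\kappa_{i+1}$, all scanned edges are promoted. If $K$ has no core, they have all just arrived and are new. Otherwise at least half of the old edges are promoted.

In each case, the number scanned is at most the number of new edges plus twice the number promoted. At a given level, an edge is new in at most one rebuild and is promoted at most once. ∎

A *stint* of an edge begins when it arrives at a level or survives a rebuild. It ends at the edge's next rebuild, promotion or deletion. By Lemma 7 there are at most $4A$ stints.

**Lemma 8.** *During one stint, an edge is scanned $O(C)$ times by raises and collapses.*

*Proof.* Let $a\le b$ be its two labels. A raised node has no outgoing half-edge, so it carries the smaller label. A raise therefore either increases $a$ without increasing $b-a$, or changes $(a,a)$ to $(a,a+1)$.

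A collapse that scans the edge without promoting it has $a<c<b$. It changes $(a,b)$ to $(a,c)$.

Thus $a$ never decreases, and there are at most two raises for each value of $a$. The difference $b-a$ can increase only from 0 to 1. Each non-promoting collapse decreases it from a value of at least 2. Since labels are at most $C+1$, there are at most $C$ such collapses. ∎

We now add up the costs, in units.

- **Promotions.** Each arrival accounts for $O(1)$ color changes and at most one merge. The total is $O(At)$.
- **Rebuilds.** A rebuilt node with $k$ edges has at most $k+2$ children. The greedy extension uses union–find with sizes. Apart from its call to Promote, the rebuild costs $O(kt)$. By Lemma 7 the total is $O(At)$.
- **Raises and collapses, excluding locating and Promote.** These cost $O(1)$ per scanned half-edge. By Lemma 8 the total is $O(AC)$.
- **Locating.** One collapse spends $O(1+N_{c+1}+|F|t)$. It scans more than $N_{c+1}$ half-edges, which pays for the first two terms. The last term sums to $O(At)$.
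- **Periodic scans.** By (S4) and $N_2\ge n^2$, label $c$ costs $O(HN_c)$ once every $N_c$ updates. The total is $O(UHC)$.
- **Remaining work.** The deletion stages and the per-update costs in Lemmas 2–4 total $O(UHt)$.

Since $A\le HU$ and $C=O(t)$, the total time is
$$O(UHtg^2)=O\big(U\log^{3/2}n\,(\log\log n)^2\big).$$
A query takes $O(H/g)=O(\log n/\log\log n)$ time. This proves Theorem 1, given the three tools.

## 5. Locating: proof of Lemma 2

### Probes and stamps

At the start of update $T$, on an edge $uv$, create two *probes* $(T,u)$ and $(T,v)$. Their *time* is $T$. Each has a trail from depth 0, built by following parent pointers. We keep these two trails exact throughout the update by correcting one entry at each split.

Each node stores a *stamp*: a probe of largest time whose vertex lies in the node. If there is none, the stamp time is 0.

At the start of an update we stamp the ancestors of $u$ and $v$. A merge keeps the later stamp. A split separates $u$ from $v$, so its two parts receive the two current probes. Consequently, neither of the following ever decreases:

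- the stamp time of the node carrying a given name;
- the stamp time of a given vertex's ancestor at a given depth.

### Hops

Consider a trail of $x$ from depth $d$ with date $D$. Call an entry *dirty* if the node it names has stamp time at least $D$, and *clean* otherwise. Regard $x$ itself as a clean entry at depth $H$.

**Claim.** *If entry $j$ is clean, all entries from $j$ onward are correct. If it is dirty, the true depth-$j$ ancestor of $x$ has stamp time at least $D$.*

*Proof.* Suppose no ancestor of $x$ at depth at least $j$ has been split since the moment in update $D$ when the trail was exact. Then these entries are correct, and both statements hold.

Otherwise consider the first such split, in an update $T'\ge D$. Just before it, entry $j$ names the true ancestor, which contains the probes of time $T'$. From then on, entry $j$ is dirty and the true ancestor has stamp time at least $D$. Again both statements hold. ∎

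If entry $d$ is clean, the trail is exact. Otherwise binary search finds a dirty entry $j$ followed by a clean entry $j+1$. Let $z$ be the parent of the node at entry $j+1$, and let $\pi$ be the stamp of $z$.

By the claim, $z$ is an ancestor of $x$ and $\pi$ has time at least $D$. The vertex of $\pi$ lies in $z$. So replacing the entries at depths at most $j$ by those of an exact trail of $\pi$ makes our trail exact.

We call this reduction a *hop* to $\pi$. It costs $O(1)$ units.

### Refreshing probes

The *age* of a probe is the current update number minus its time. At the start of update $T$, the probes of time $T-1$ are still exact, and we give them date $T$. Thus every probe of positive age has a date greater than its time. A hop from it leads to a strictly younger probe.

It follows that all probes of age at most $a$ can be made exact, youngest first, in $O(1+a)$ units. Call this operation Refresh$(a)$. It gives these probes the current date.

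At the start of update $T$, perform Refresh$(2^{k+2})$, where $2^k$ is the largest power of two dividing $T$. The total cost is $O(U\log U)=O(UH)$ units.

During update $T$, a probe of age $a\ge1$ then has date greater than $T-a/2$. This is immediate for $a=1$. Otherwise choose $k$ with $2^{k+1}\le a<2^{k+2}$. The latest update whose number is divisible by $2^k$ has number greater than $T-a/2$, and it refreshed the probe.

Hence a hop from a probe of age $a\geq1$ leads to a probe of age less than $a/2$.

### A batch

First perform Refresh$(r)$. For each given trail, follow hops until reaching a trail known to be exact, and then copy prefixes back along the hops.

The first hop leads to a probe of age less than $\Delta$, and each later hop halves the age. Probes of age at most $r$ are exact. So each trail needs $O(1+\log(\Delta/r))$ hops. ∎

## 6. Colors: proof of Lemma 3

### 6.1 Segments

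A color of level $i$ *lives* at depths $i+1,\dots,H$. Its *trie* is the subforest formed by the nodes at these depths that meet the color.

Nodes are normally *closed*. During a deletion, some will be *open*, and every ancestor of an open node will be open. Operations (a)–(d) and merges will occur only at depths where all nodes are closed.

An *interval* is a range of depths $[p,p+2^k]\subseteq[0,H]$ with $2^k$ dividing $p$. There are fewer than $2H$ intervals, of $g+1$ different lengths.

A downward path in a trie is *straight* if it spans an interval and one of the following holds:

- it has length 1;
- each of its nodes except the last is closed and has exactly one child in the trie.

The halves of a straight path of length at least 2 are straight. Two straight paths that share an edge are nested. The maximal straight paths, called *segments*, therefore partition the edges of the trie. A path of closed nodes with no branching in its interior meets $O(g)$ segments.

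We store one *record* for each path that is a segment of some color. It holds a mask of those colors, and the names of the path's nodes except the last. The names form a persistent complete binary tree, in the same format as a subtree of a trail.

A record is listed at its bottom node, which has at most one such record of each length. A record with top node $z$ and interval $I$ also belongs to a *bag* $B(z,I)$.

### 6.2 Bags

Bags support each of the following in one amortized step:

- insert or delete a record, or unite two bags;
- return the masks of colors occurring in at least one record and in at least two records;
- report the next record containing a given color.

A change to a record's mask is a deletion followed by an insertion.

To implement a bag, divide its records into buckets of fewer than $2H$ records. Each bucket is a balanced tree whose nodes store the two masks for their subtrees. One bucket, the buffer, receives all insertions. Once it has at least $H$ records it is *sealed*, and afterwards it only loses records.

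A bag that has acquired a sealed bucket has a directory. For each color, the directory lists the sealed buckets containing it. It also stores the sum, over these buckets, of the number of occurrences capped at two, and it maintains the two resulting masks.

Each bucket–color pair changes its capped count at most twice. So the directory work is $O(H)$ steps per sealed bucket, paid for by the insertions that filled it.

To unite bags, concatenate their buffers and seal the result if necessary. If both bags have directories, combine them in $O(H)$ steps. Charge this to the creation of the directory that disappears.

It follows that we can *halve* a record, or *join* two records over the halves $I_1,I_2$ of an interval, for a whole mask of colors in $O(1)$ steps. Let the two records have top nodes $a$ and $z$. Their join is straight for a color present in both exactly when $a$ is closed and the color occurs only once in each of $B(a,I_1)$ and $B(z,I_2)$. We then call the join *legal* for that color.

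### 6.3 The potential

Let $a$ be a node, let $I$ be an interval starting at its depth, and let $w$ range over its descendants at the last depth of $I$. A color living at the depth of $a$ *points to $w$* if $w$ is the only such descendant meeting it.

The *weight* of $w$ is a sum over levels. Level $i$ contributes 2 if $\mathrm{all}_i$ points to $w$. Otherwise it contributes 1 if $\mathrm{out}_i$ points to $w$, and 0 if not. For fixed $(a,I)$, the weights sum to at most $2H$. Define
$$s(a,I)=\sum_w\min\{\mathrm{weight}(w),t\},\qquad \psi(a,I)=\max\{0,\ s(a,I)-2t\}.$$
The potential is $\Psi=\sum_{a,I}\psi(a,I)$, measured in steps. It is initially zero.

For a vertex $x\in a$, let $e_x(a,I)$ count the colors that live at the depth of $a$ and meet $a$, but do not meet the ancestor of $x$ at the last depth of $I$. Every color pointing to another descendant is counted. Hence

$$\text{at most }1+e_x(a,I)\text{ descendants are pointed to, and }\ s(a,I)\le t+2e_x(a,I).\tag{2}$$

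Fix $x$, a moment in time and an interval length. Along the ancestors of $x$, each color is counted at most once. Therefore

$$\sum_{(a,I)}e_x(a,I)\le2H.\tag{3}$$

### 6.4 Operations (a)–(d)

**Testing and listing.** To test $X$, inspect the masks of its bags.

To list, traverse the $\lambda$-segments below $X$. A trie with $k\ge1$ leaves consists of fewer than $2k$ paths without interior branching, so it has $O(kg)$ segments. At each segment, substitute its tree of names into the trail under construction. This takes $O(kg)$ steps and proves (a).

**Removing $x$.** Follow the $\lambda$-segments upward from $x$, removing $\lambda$ from each. Stop at a node with another $\lambda$-segment below it, or at depth $i+1$. Report the depth-$(i+1)$ node if it has lost the color.

If the stopping node now has exactly one child in the trie, every newly straight path contains the edge to that child. At most $g$ successive joins restore the segments. The actual cost is $O(g)$ steps.

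A weight for $(a,I)$ can increase only if $a$ retains $\lambda$ while the ancestor of $x$ at the last depth of $I$ loses it. This happens for at most one interval of each length. So $\Psi$ increases by $O(g)$, proving (b).

**Adding $x$.** Call a node *visible* if a $\lambda$-segment starts there. Let $d$ be the depth of the deepest visible ancestor of $x$, or $d=i+1$ if there is none.

Suppose $d'>i+1$ is obtained from $d$ by clearing a suffix of its binary digits. Then the ancestor at depth $d'$ is also visible. Otherwise it would be interior to a segment. That segment's interval would also contain $d$ in its interior. Since the segment does not branch, the ancestor at depth $d$ would be interior to it, a contradiction.

We can therefore find $d$ bit by bit, starting with the most significant. Keep a tentative bit exactly when the resulting depth is at most $i+1$ or the ancestor there is visible. With the trail, this takes $O(g)$ steps.

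If a $\lambda$-segment of length greater than 1 starts at the ancestor at depth $d$, it leaves the path to $x$. Halve it repeatedly for $\lambda$, always continuing in the half where it leaves that path. This finds the new branching node and removes exactly the paths that cease to be straight.

Now add the $O(g)$ segments of the new branch to $x$, taking their trees of names from the trail. The actual cost is $O(g)$ steps.

A weight can increase only when both $a$ and $w$ are ancestors of $x$, and then by at most 2. If $\psi(a,I)$ increases, then afterwards $s(a,I)>2t$, so $e_x(a,I)>t/2$ by (2). By (3), this holds for at most $4H/t$ intervals of each length. Thus $\Psi$ increases by $O(gH/t)=O(gt)$, proving (c).

For (d), use the same insertion procedure, and let $k=|X\cap\mathrm{all}_i|$. Adding vertices to $\mathrm{out}_i$ changes no weight for $(a,I)$ if $\mathrm{all}_i$ points to a descendant. So weights increase only where the trie of $\mathrm{all}_i$ branches below $a$ within $I$. There are fewer than $k$ such pairs $(a,I)$ of each length in the subtree of $X$. The actual cost and the potential increase are both $O(kg)$ steps, proving (d).

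### 6.5 Merges

Suppose $X$ and $X'$ are merged at depth $j$. Let $M$ be the set of colors that live at depth $j$ and meet both nodes. Each such color either branches at their parent or begins to live at depth $j$. It therefore has segments starting at both nodes, so $M$ can be read from their bags. The tries of all other colors change only by renaming.

Proceed as follows.

1. In decreasing order of length, halve for the colors in $M$ every record of length greater than 1 starting at $X$ or $X'$.
2. Unite corresponding bags. Combine records of equal length ending at $X$ and $X'$.
3. In increasing order of length, perform the legal joins that produce a record ending at the merged node.

For a color in $M$, the merged node branches, and only its parent can have stopped branching. Every newly straight path thus ends at the merged node, and the procedure restores the segments. Apart from the halvings, it takes $O(g)$ steps.

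Fix an interval $I$ starting at depth $j$. Call a descendant $w$ *affected* if, before the merge, a color of $M$ points to it from $X$ or $X'$. The number of halvings over $I$ is at most the number of affected descendants.

No weight for this interval increases, and the weight of each affected descendant decreases. Indeed, if $\mathrm{all}_i\in M$ pointed to it, the contribution of level $i$ drops from 2 to at most 1. If $\mathrm{out}_i\in M$ pointed to it, then $\mathrm{all}_i\in M$ too, and the contribution drops to 0.

At most $4H/t$ descendants had weight greater than $t$. Write $s,s',\psi,\psi'$ for the values at $X,X'$ before the merge, and $s^*,\psi^*$ for the values after it. The number of affected descendants is at most
$$4H/t+s+s'-s^*\ \le\ 4H/t+4t+(\psi+\psi'-\psi^*).$$
The amortized cost is thus $O(t)$ steps for each of the at most $g+1$ intervals starting at depth $j$.

For an interval ending at depth $j$, only the term of the merged node can increase, and by at most $t$. All other intervals are unaffected. A merge therefore costs $O(gt)$ amortized steps, which is $O(t)$ units.

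### 6.6 Splits

Before the first stage of a deletion of level $\ell$, open the ancestors of $u$ at depths $0,\dots,\ell$, from the top down. To open $z$, halve all records of length greater than 1 starting there, in decreasing order of length.

A node $K$ that is split is the deepest open node, so all records touching it have length 1. Move the record leading to the detached child, if any, to $K'$ and correct its stored name. If there is a parent, set the masks of the records from it to $K$ and $K'$ using their bags, retaining only colors that live at the parent's depth. No other record names $K$, so all stored names remain correct.

Then close $K$ and $K'$. When the deletion ends, close the remaining open nodes from the bottom up. In stage $i$ all nodes deeper than $i$ are thus closed, as required.

When a node $z$ is closed, its parent is open or absent. So all newly straight paths start at $z$. Process the intervals $I$ of length at least 2 starting at its depth, in increasing order of length. Let $I_1,I_2$ be the halves of $I$.

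1. Find the records of $B(z,I_1)$ containing a color that occurs only once in that bag.
2. For each such record, with bottom $y$, compute the mask of colors that have a legal join with a record of $B(y,I_2)$.
3. Perform these joins.

Records are found by choosing a color from the relevant mask and then discarding from that mask all colors of the record found. Each record examined in step 1 has a bottom that is pointed to for $I_1$. Each join produces a different bottom that is pointed to for $I$.

By (2), opening or closing a node $z$ containing $x\in\{u,v\}$ therefore costs
$$O\Big(\sum_I\big(1+e_x(z,I)\big)\Big)$$
steps. By (3), the initial openings and the final closings cost $O(Hg)$ steps in total.

Now consider a split at depth $j$. For an interval ending at depth $j$, the potential increases by at most $2t$. For an interval $I$ starting there, (2) gives $\psi(z,I)\le2e_x(z,I)$ for the part $z$ containing $x\in\{u,v\}$. Other intervals are unaffected.

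It remains to sum these values $e_x(z,I)$, each taken just after its split. Fix $x$ and an interval length. Suppose a color is counted at the split at depth $j$, so that it meets the depth-$j$ ancestor of $x$. During the rest of the deletion that ancestor only grows.

Consider a later split, at a depth $j'$ where the color lives. The color has level less than $j'$, so it has not yet been modified in this deletion. An interval of the fixed length starting at $j'$ ends at depth at most $j$. The color therefore meets the ancestor of $x$ at its last depth and is not counted again.

So the sum is at most $2H$ for each $x$ and each length. The whole deletion costs $O(Hg+Ht)$ amortized steps, proving (e). ∎

## 7. Queries: proof of Lemma 4

Call a node a *gate* if its depth is a multiple of $g$, and a *fork* if it has at least two children. We maintain two kinds of direct pointers.

- Every non-root gate points to its nearest proper ancestor that is a gate or a fork.
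- Every fork that is not a gate points to its nearest gate ancestor, which keeps it in a list.

From a leaf, fewer than $g$ parent pointers lead to a gate. From a gate, at most two pointers lead to the next gate. The root is reached in $O(g+H/g)=O(H/g)$ worst-case time, without resolving any names.

A merge or split changes the parent or the fork status of $O(1)$ nodes. A node whose fork status changes has at most two children. The affected gate pointers therefore lie at the ends of $O(1)$ downward chains of single-child nodes, each of length at most $g$. These pointers, and the pointer of any new fork, are repaired in $O(g)$ time.

If gates at depth $j$ are merged or split, we also recompute the pointers of all forks in their lists, in $O(g)$ time each. By (1) and the hypothesis, such a list has length at most
$$\sum_{r=1}^{g-1}\frac{\kappa_j}{\kappa_{j+r+1}}=O\big((8/7)^g\big)=O(\sqrt H).$$
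The cost is within $O(t)$ units. This proves Lemma 4 and completes the proof of Theorem 1. ∎
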